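\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Real}{Re}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\dn}{\mathbf d_n}
\newcommand{\hn}{\mathbf h_n}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\eps}{\varepsilon}

\title{Limit profile for noisy quantum lattice dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
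\maketitle

\begin{center}\textbf{Résumé}\end{center}
Toute dynamique quantique unitale, locale et invariante par translation, soumise à un bruit dépolarisant, présente un cutoff. Son profil est gaussien lorsqu'on le paramètre par l'entropie.
\begin{center}\textbf{Rezumo}\end{center}
Ĉiu loka, translacie invarianta kaj unuokonserva kvantuma dinamiko kun malpolariza bruo miksiĝas abrupte. Ĝia profilo, parametrigita per la entropio, estas gaŭsa.
\begin{center}\textbf{Abstract}\end{center}
Let qubits on a torus evolve under any translation-invariant finite-range Hamiltonian, or unital Lindbladian, together with depolarizing noise of any positive rate. We prove that the system has a cutoff in trace distance with a bounded window, for the worst initial state, entangled or not. The distance to equilibrium is asymptotically $\erf(\sqrt{\mathbf h}/2)$, where $\mathbf h$ is the worst-case relative entropy. No reversibility, integrability or weak coupling is assumed.

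\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a dimension $\nu\geq1$ and put a qubit at each of the $n=L^\nu$ sites of the torus $(\bbZ/L\bbZ)^\nu$. On any system of qubits, $\tau$ denotes the normalized trace, and we set
\[
\langle X,Y\rangle=\tau(X^*Y),\qquad \norm X_p=\tau(|X|^p)^{1/p}.
\]
A state is described by its \emph{density}, an operator $f\geq0$ with $\tau(f)=1$. The maximally mixed state is thus $f=1$, and the entropy of $f$ relative to it is $\Ent f=\tau(f\log f)$. Partial traces are normalized too. For a set $A$ of sites, $E_A$ is the channel which replaces the qubits of $A$ by maximally mixed ones.

Fix a finite set $F\subset\bbZ^\nu$ and a Lindblad generator on the qubits of $F$,
\[
V_0X=-i[H_0,X]+\sum_k\Bigl(J_kXJ_k^*-\tfrac12J_k^*J_kX-\tfrac12XJ_k^*J_k\Bigr),
\qquad\text{with }V_0(1)=0.
\]
The main example is a pure Hamiltonian interaction, for which there is no $J_k$. Let $V_x$ be the translate of $V_0$ by $x$, fix a noise rate $\gamma>0$, and define
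\[
V=\sum_xV_x,\qquad W=\sum_x(1-E_x),\qquad \cL=V-\gamma W,\qquad \Phi_t=e^{t\cL}.
\]
We measure the distance to equilibrium in trace norm and in entropy:
\[
\dn(t)=\sup_f\tfrac12\norm{\Phi_tf-1}_1,\qquad \hn(t)=\sup_f\Ent(\Phi_tf).
\]
Both suprema are over all densities.

It is known that $\hn(t+u)\leq e^{-2\gamma u}\hn(t)$, so the system is mixed shortly after time $\frac1{2\gamma}\log n$. This bound ignores the interaction, which can make mixing much faster by turning local observables into larger and more fragile ones. Kastoryano, Reeb and Wolf \cite{KRW} raised the question of cutoff for quantum semigroups in 2012. To our knowledge, it has remained open for general interacting systems such as these, and so has the shape of the transition. We answer both questions for the whole class above.

\begin{thm}\label{main}
For all $\nu$, $V_0$ and $\gamma$,
\[
\sup_{t\geq0}\ \Bigl|\dn(t)-\erf\Bigl(\tfrac12\sqrt{\hn(t)}\Bigr)\Bigr|\xrightarrow[n\to\infty]{}0,
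\]
where $\erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-y^2}\,dy$.
\end{thm}

Let $t_n$ be the unique time at which $\hn(t_n)=1$. We will see that $t_n\to\infty$. The exponential decay of $\hn$ then gives the following.

\begin{corollary}[Cutoff with bounded window]\label{cutoff}
For every $x\geq0$,
\[
\liminf_{n\to\infty}\dn(t_n-x)\geq\erf\bigl(e^{\gamma x}/2\bigr),\qquad
\limsup_{n\to\infty}\dn(t_n+x)\leq\erf\bigl(e^{-\gamma x}/2\bigr).
\]
\end{corollary}

To locate $t_n$, let $a_L(t)$ be the $2\to2$ norm of $\Phi_t$ on the traceless operators of the torus of side $L$. The function $a(t)=\limsup_{L\to\infty}a_L(t)$ is submultiplicative and at most $e^{-\gamma t}$. Hence
\[
\lambda=\lim_{t\to\infty}-\frac1t\log a(t)
\]
exists in $[\gamma,\infty]$. This is the relaxation rate in infinite volume.

\begin{thm}\label{location}
We have $t_n\geq(\log n)^c$ for some $c>0$ and all large $n$, and
\[
\frac{t_n}{\log n}\xrightarrow[n\to\infty]{}\frac1{2\lambda}.
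\]
If moreover $\cL$ is a normal operator on $L^2$ for every $L$, for instance if $V_0$ is self-adjoint, then $\lambda<\infty$ and, for every $x\in\bbR$,
\[
\dn(t_n+x)\xrightarrow[n\to\infty]{}\erf\bigl(e^{-\lambda x}/2\bigr).
\]
\end{thm}

The case $V_0=0$ shows that both bounds of Corollary \ref{cutoff} are optimal.

\paragraph{Remaining questions}
When $\cL$ is not normal, we do not claim that $\hn(t_n+x)$ converges, since slow modes might oscillate. This is why Theorem \ref{main} uses the entropy as its clock. We expect that theorem to hold without translation invariance, but we do not prove it. Non-unital noise is not treated here.

\subsection{Earlier work and outline of the proof}

\paragraph{Earlier work}
Aharonov, Ben-Or, Impagliazzo and Nisan \cite{ABIN} showed that depolarizing noise erases any unitary computation in logarithmic time. The sharp entropy decay rate for qubits comes from hypercontractivity \cite{MO,King,KT}, see also \cite{MSW}. It is the basis of known limitations on noisy devices \cite{SG}. Nelson, Rajakumar and Gullans \cite{NRG} combine entropy decay with a decomposition into blocks to study noisy local circuits. On the cutoff side, Kastoryano, Reeb and Wolf \cite{KRW} proved pre-cutoff for non-interacting systems, and cutoff under extra assumptions such as separable initial states. Vernier \cite{Vernier} exhibited cutoffs in solvable quadratic fermionic systems. For non-reversible generators the finite-volume spectral gap need not govern relaxation \cite{MS}, which explains the order of the limits in the definition of $\lambda$.

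Our proof uses several known ideas. Reducing mixing on a large torus to an $L^2$ quantity on a polylogarithmic one, with the help of hypercontractivity, is due to Lubetzky and Sly \cite{LS} for the Ising model. To compute an $L^1$ distance, we keep finitely many levels of an orthogonal expansion and discard the others by an $L^2$ bound, as in Teyssier's approximation lemma \cite{Teyssier}. We remove correlations by conditioning on a few measurements, following Raghavendra and Tan \cite{RT} and Brandão and Harrow \cite{BH}. Lemma \ref{fewmodes} is a version of the truncation to low-weight Pauli paths of \cite{AGLLV}.

Three difficulties are specific to our setting. First, the initial state may be entangled across blocks, and maximal output $2$-norms of channels are not multiplicative in general \cite{HW}. Lemma \ref{mult} shows that they almost are for very noisy channels. Second, the generator is not self-adjoint, and we use analyticity in time in place of the spectral theorem. Third, the regions between the blocks have to be discarded, which we do through entropy production.

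\paragraph{Plan of the article}
Section \ref{sec2} treats tensor powers of very noisy channels and does not involve the lattice. Section \ref{sec3} collects estimates on $\Phi_t$ which hold in every volume. Section \ref{sec4} proves the two theorems. Throughout, $c$ and $C$ are positive constants depending only on $\nu$, $V_0$ and $\gamma$.

\paragraph{Outline of the proof}
Cut the torus into $N$ cubes of polylogarithmic side, separated by thin corridors $\cC$. Near the mixing time the corridors carry a negligible entropy. Once they are erased, the dynamics acts on the cubes through independent copies of one channel $\Psi_t$:
\[
\dn(t)\approx\sup_f\tfrac12\norm{E_\cC\Phi_tf-1}_1\approx\sup_f\tfrac12\norm{\Psi_t^{\otimes N}f-1}_1.
\]
Entanglement between the cubes turns out to be useless. For product inputs, the central limit theorem gives
\[
\sup_{f_1,\dots,f_N}\tfrac12\Bigl\lVert\bigotimes_i\Psi_tf_i-1\Bigr\rVert_1\approx\tfrac12\bbE\bigl|e^{sZ-s^2/2}-1\bigr|=\erf(s/\sqrt8),
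\]
where $Z$ is a standard Gaussian and $s=\sqrt N\sup_f\norm{\Psi_tf-1}_2$. The same approximations give $\hn(t)\approx s^2/2$, and it remains to eliminate $s$.

\section{Tensor powers of very noisy channels}\label{sec2}

Any channel between two systems of qubits can be written as
\begin{equation}\label{form}
\Psi f=\tau(f)1+\sum_{j=1}^m\tau(A_jf)B_j,
\end{equation}
with the $A_j$ Hermitian and nonzero, and the $B_j$ Hermitian, traceless and orthonormal. Given a linear map written in this form, positive or not, we put
\[
\eps_p=\sup_{f\text{ density}}\norm{\Psi f-1}_p,\qquad a_j=\norm{A_j}_\infty,\qquad \mu=\sum_ja_j.
\]

\begin{prop}\label{weak}
Let $N\to\infty$ along some sequence, and let $\Psi$ be a channel depending on $N$, written as in \eqref{form}. Assume that
\[
\sqrt N\eps_2\to s\in(0,\infty),\qquad \max(\eps_4,\mu)\leq N^{-1/2+o(1)},\qquad \log m\leq N^{o(1)}.
\]
Then, with suprema over all densities on the $N$ inputs,
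\[
\sup_f\tfrac12\norm{\Psi^{\otimes N}f-1}_1\to\erf(s/\sqrt8),\qquad \sup_f\Ent(\Psi^{\otimes N}f)\to s^2/2.
\]
\end{prop}

We start with an $L^2$ bound.

\begin{lemma}[Almost multiplicativity]\label{mult}
For every linear map of the form \eqref{form} and every $N$,
\[
Z_N:=\sup_{f\text{ density}}\norm{\Psi^{\otimes N}f}_2^2\leq\bigl(1+(\eps_2+\mu^2)^2\bigr)^N.
\]
\end{lemma}

\paragraph{Proof}
We have $Z_0=1$, and $Z_N\geq Z_{N-1}$ by taking product inputs. Let $f$ attain $Z_N$. Expanding on the last factor,
\[
\Psi^{\otimes N}f=g\otimes1+\sum_jg_j\otimes B_j,\qquad Z_N=\norm g_2^2+\sum_j\norm{g_j}_2^2.
\]
Fix $j$ and measure the last input with the two effects $(1\pm A_j/a_j)/2$. Let $p_\pm$ be the probabilities of the outcomes. Let $u_\pm$ be the images under $\Psi^{\otimes(N-1)}$ of the conditional densities of the other inputs. Then
\[
g=p_+u_++p_-u_-,\qquad g_j=a_j(p_+u_+-p_-u_-),\qquad\norm{u_\pm}_2^2\leq Z_{N-1}.
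\]
In particular $\norm g_2^2\leq Z_{N-1}$ and $\norm{g_j}_2^2\leq a_j^2Z_{N-1}$. Since $\sum_ja_j^2\leq\mu^2$, the maximality of $f$ gives
\[
\norm g_2^2\geq Z_N-\mu^2Z_{N-1}\geq(1-\mu^2)Z_{N-1}.
\]
So the measurement barely changes the other outputs:
\[
\sum_\pm p_\pm\norm{u_\pm-g}_2^2=\sum_\pm p_\pm\norm{u_\pm}_2^2-\norm g_2^2\leq\mu^2Z_{N-1}.
\]
Let $c_j=a_j(p_+-p_-)$ be the expectation of $A_j$ in the last input. We obtain
\[
\norm{g_j-c_jg}_2=a_j\norm{p_+(u_+-g)-p_-(u_--g)}_2\leq a_j\mu\sqrt{Z_{N-1}}.
\]
As $\sum_jc_j^2\leq\eps_2^2$, Minkowski's inequality yields $\sum_j\norm{g_j}_2^2\leq(\eps_2+\mu^2)^2Z_{N-1}$. The lemma follows by induction. \qed

\medskip
An operator $X$ on the $N$ outputs has an orthogonal decomposition $\sum_{S\subset[N]}X_S$, where $X_S$ is traceless on each factor in $S$ and is the identity on the others. We call $|S|$ the \emph{level} of $X_S$. Replacing every $A_j$ by $2A_j$ multiplies level $k$ of $\Psi^{\otimes N}f$ by $2^k$. Under the assumptions of Proposition \ref{weak}, Lemma \ref{mult} applied to this new map therefore gives
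\begin{equation}\label{tail}
\sum_S4^{|S|}\norm{(\Psi^{\otimes N}f)_S}_2^2\leq\exp\bigl(N(2\eps_2+4\mu^2)^2\bigr)=O(1),
\end{equation}
uniformly in $f$.

Call an operator a \emph{product output} if it equals $\bigotimes_{i=1}^N(1+\delta_i)$, where each $\delta_i$ is either $0$ or $\Psi f_i-1$ for some density $f_i$. The bound \eqref{tail} also holds for product outputs, and hence for their convex combinations.

\begin{lemma}\label{pin}
Under the assumptions of Proposition \ref{weak}, $\Psi^{\otimes N}f$ is at $L^2$ distance $o(1)$ from a convex combination of product outputs, uniformly in $f$.
\end{lemma}

\paragraph{Proof}
Measure each input with the $2m$ effects $(a_j\pm A_j)/(2\mu)$, and let $X_1,\dots,X_N$ be the outcomes. Put $Y_i=\pm\mu B_j$ when $X_i=(j,\pm)$. By \eqref{form},
\[
(\Psi^{\otimes N}f)_S=\bbE\bigotimes_{i\in S}Y_i.
\]
For $J\subset[N]$, define
\[
g_J=\bbE\bigotimes_{i\notin J}\bigl(1+\bbE[Y_i\mid X_J]\bigr),
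\]
extended by the identity on $J$. We have $\bbE[Y_i\mid X_J]=\Psi f_i-1$, where $f_i$ is the conditional density of input $i$. So $g_J$ is a convex combination of product outputs.

Let $|S|=k$, so that $\norm{\bigotimes_{i\in S}Y_i}_2=\mu^k$. If $S$ meets $J$, then $(g_J)_S=0$ and $\norm{(\Psi^{\otimes N}f-g_J)_S}_2\leq\mu^k$. Otherwise we apply Pinsker's inequality to the conditional law of $X_S$ and the product of its marginals. Writing $\mathsf H$ for Shannon entropy, we get
\[
\norm{(\Psi^{\otimes N}f-g_J)_S}_2^2\leq2\mu^{2k}\Bigl(\sum_{i\in S}\mathsf H(X_i\mid X_J)-\mathsf H(X_S\mid X_J)\Bigr).
\]
Let $e_u$ be the average of $\mathsf H(X_i\mid X_J)$ over $|J|=u$ and $i\notin J$. This sequence is non-increasing and lies in $[0,\log(2m)]$. By the chain rule, the average of the last bracket over $|J|=u$ and $S$ disjoint from $J$ is $\sum_{v<k}(e_u-e_{u+v})$.

Put $q=\lfloor\sqrt N\rfloor$, choose $u$ uniformly in $\{0,\dots,q-1\}$, and choose $J$ uniformly among the sets of size $u$. Telescoping in $u$, we find for each fixed $k$ that
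\[
\bbE_J\sum_{|S|=k}\norm{(\Psi^{\otimes N}f-g_J)_S}_2^2\leq(N\mu^2)^k\Bigl(\frac{2k^2\log(2m)}q+\frac{kq}N\Bigr)\leq N^{-1/2+o(1)}.
\]
By \eqref{tail}, the levels above $M$ contribute $O(4^{-M})$. Letting $N\to\infty$ and then $M\to\infty$, we conclude that $\norm{\Psi^{\otimes N}f-\bbE_Jg_J}_2\to0$. \qed

\paragraph{Proof of Proposition \ref{weak}}
Let $\varphi(x)$ be either $|x-1|/2$ or $x\log x$. The map $g\mapsto\tau(\varphi(g))$ is convex on densities. If two densities are bounded in $L^2$ and at $L^2$ distance $o(1)$, then so are their ordered eigenvalues, by the Hoffman--Wielandt inequality. As $\varphi$ is continuous and $\varphi(x)=o(x^2)$ at infinity, the two values of $\tau(\varphi(\cdot))$ then differ by $o(1)$. By Lemma \ref{pin}, it therefore suffices to prove the upper bounds for product outputs.

The eigenvalue distribution of a product output is the law of $\prod_i(1+\xi_i)$, where the $\xi_i$ are independent and centred, with
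\[
\bbE\xi_i^2=\norm{\delta_i}_2^2\leq\eps_2^2,\qquad\sum_i\bbE\xi_i^4\leq N\eps_4^4\to0.
\]
Along a subsequence, $\sum_i\bbE\xi_i^2\to\sigma^2$ with $0\leq\sigma\leq s$. Then $\sum_i\xi_i$ converges in law to $\sigma Z$, while $\sum_i\xi_i^2\to\sigma^2$ and $\max_i|\xi_i|\to0$ in probability. Thus the product converges in law to $e^{\sigma Z-\sigma^2/2}$, and it is bounded in $L^2$. Its two $\varphi$-moments tend to $\erf(\sigma/\sqrt8)$ and $\sigma^2/2$, which increase with $\sigma$. Finally, $N$ copies of an input attaining $\eps_2$ give $\sigma=s$. \qed

\section{The noisy semigroup}\label{sec3}

In this section the torus is arbitrary, provided it is large enough to contain $F$, and $b$ denotes its number of sites. No constant depends on $b$.

A Pauli string is an eigenvector of $W$, whose eigenvalue is its \emph{weight}, the number of its non-identity factors. Each $e^{tV}$ is a unital channel, so it contracts every $L^p$ norm and decreases $\Ent$. In particular $\Real\langle X,VX\rangle\leq0$, and $\norm{\Phi_tX}_2\leq e^{-\gamma t}\norm X_2$ for traceless $X$.

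\subsection{Hypercontractivity}

King \cite{King} proved that $\norm{e^{-tW}X}_q\leq\norm X_p$ for all $X$, whenever $p>1$ and $q-1=e^{2t}(p-1)$. By Trotter's product formula it follows that
\begin{equation}\label{hyper}
\norm{\Phi_tX}_q\leq\norm X_p\qquad\text{for }q-1=e^{2\gamma t}(p-1).
\end{equation}
Differentiating at $p=1$ gives $\Ent(\Phi_tf)\leq e^{-2\gamma t}\Ent f$, the decay used in the introduction. Any density satisfies $\norm f_\infty\leq2^b$, hence $\norm f_{1+1/b}\leq2$. So $\norm{\Phi_tf}_2\leq2$ when $e^{2\gamma t}=b$, and
\begin{equation}\label{burn}
\norm{\Phi_{t_0}f-1}_2\leq1,\qquad\text{where }t_0=\frac{2+\log b}{2\gamma}.
\end{equation}

\subsection{Large weights are rare}

Let $P_x=1-E_{x+F}$. Since $V_0$ is unital and annihilates the trace, $V_x=P_xV_xP_x$. Moreover $\sum_xP_x\leq|F|W$. Hence there is a constant $\kappa\geq\gamma$ such that
\begin{equation}\label{formbound}
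|\langle X,VX\rangle|\leq\kappa\langle X,WX\rangle.
\end{equation}
Let $\Pi_w$ be the orthogonal projection on the strings of weight greater than $w$.

\begin{lemma}\label{smooth}
There is a constant $\alpha>0$ such that $\norm{\Pi_w\Phi_1}_{2\to2}\leq e^{-\alpha w}$ for all $w\geq0$.
\end{lemma}

\paragraph{Proof}
For $0\leq u\leq1$, the map $e^{uW}V_xe^{-uW}-V_x$ acts only on $x+F$, has $2\to2$ norm at most $Cu$, and is unchanged when multiplied by $P_x$ on either side. Therefore
\[
\Real\langle Y,e^{uW}\cL e^{-uW}Y\rangle\leq(Cu-\gamma)\langle Y,WY\rangle.
\]
Set $Y_u=e^{\alpha uW}\Phi_uX$ with $\alpha\leq1$. For $0\leq u\leq1$,
\[
\frac d{du}\norm{Y_u}_2^2\leq2(\alpha+C\alpha-\gamma)\langle Y_u,WY_u\rangle,
\]
which is non-positive if $\alpha$ is small enough. Thus $\norm{e^{\alpha W}\Phi_1X}_2\leq\norm X_2$. \qed

\begin{lemma}[Few slow modes]\label{fewmodes}
For integers $k\geq1$ and $w\geq0$, at most $k(4b)^w$ singular values of $\Phi_k$ exceed $e^{-\alpha wk}$.
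\end{lemma}

\paragraph{Proof}
We have
\[
\Phi_1^k-(\Pi_w\Phi_1)^k=\sum_{i=0}^{k-1}\Phi_1^{k-1-i}(1-\Pi_w)\Phi_1(\Pi_w\Phi_1)^i.
\]
Each summand has rank at most $(4b)^w$, and $(\Pi_w\Phi_1)^k$ has norm at most $e^{-\alpha wk}$. \qed

\subsection{Signals do not vanish suddenly}

\begin{lemma}\label{slow}
There is a constant $\beta\in(0,1)$ such that, if $\norm X_2\leq1$ and $0\leq u\leq\beta t/4$ with $t>0$, then
\[
\norm{\Phi_{t-u}X}_2\leq\norm{\Phi_tX}_2^{\,1-2\sqrt{u/(\beta t)}}.
\]
Moreover, if $X$ is a Pauli string of weight one, then $\norm{\Phi_tX}_2\geq\exp(-(t+2)^C)$ for all $t\geq0$.
\end{lemma}

\paragraph{Proof}
By \eqref{formbound} and $\Real\langle Y,VY\rangle\leq0$,
\[
\Real\langle Y,z\cL Y\rangle\leq\bigl(-\gamma\Real z+\kappa|\operatorname{Im}z|\bigr)\langle Y,WY\rangle\qquad(\Real z\geq0).
\]
So $e^{z\cL}$ is an $L^2$ contraction in the sector $\kappa|\operatorname{Im}z|\leq\gamma\Real z$. Choose $\beta$ such that the disc of centre $t$ and radius $\beta t$ lies in this sector. The function $z\mapsto\log\norm{e^{z\cL}X}_2$ is subharmonic. It is at most $0$ on the disc, and at most $\log\norm{\Phi_tX}_2$ on the radius $[t,t+\beta t]$.

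Slit the disc along this radius. A square root maps it to a half-disc, and shows that the harmonic measure of the circle, seen from $t-u$, equals
\[
\frac4\pi\arctan\sqrt{\frac u{\beta t}}\leq2\sqrt{\frac u{\beta t}}.
\]
The first assertion now follows from the maximum principle.

For the second, put $y(t)=-\log\norm{\Phi_tX}_2$. Since $\norm{\cL X}_2\leq C$, we have $y(t)\leq\log2$ for $t\leq c$. Taking $u=\beta t/16$ above gives $y(t)\leq2y((1-\beta/16)t)$. Iterating, $y$ grows at most polynomially. \qed

\subsection{The light cone}

We need the following form of the Lieb--Robinson bound for dissipative dynamics \cite{Poulin,NVZ}, and we recall its proof. It also applies to a disjoint union of tori with $b$ sites in total.

\begin{lemma}\label{cone}
Let $O$ be supported on a set $A$. Let $\Phi_t'$ be obtained by deleting from $\cL$ some terms $V_x$, all supported at distance at least $r$ from $A$. Then
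\[
\norm{\Phi_t^*O-\Phi_t'^*O}_\infty\leq Cbt\,e^{Ct-cr}\norm O_\infty.
\]
\end{lemma}

\paragraph{Proof}
For each local term $K$ of $\cL^*$, let $g_K(t)$ be the supremum of $\norm{\cK\Phi_t^*O}_\infty$ over the maps $\cK$ which act on the support of $K$, annihilate $1$, and have completely bounded norm at most $1$. The terms disjoint from $K$ commute with $\cK$ and generate a contraction semigroup. Hence
\[
g_K(t)\leq g_K(0)+C\int_0^t\sum_{K'}g_{K'}(u)\,du,
\]
where the sum is over the boundedly many terms whose supports meet that of $K$. We have $g_K(0)\leq\norm O_\infty$, and $g_K(0)=0$ unless the support of $K$ meets $A$. For a deleted term, iteration gives
\[
g_K(t)\leq\norm O_\infty\sum_{j\geq cr}\frac{(Ct)^j}{j!}\leq e^{eCt-cr}\norm O_\infty.
\]
We conclude by Duhamel's formula, summing over the deleted terms. \qed

\section{Proof of Theorems \ref{main} and \ref{location}}\label{sec4}

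\subsection{Reduction to a small torus}\label{reduction}

Let $r=\lceil\log^2n\rceil$, and let $\ell$ be an integer with $\log^6n\leq\ell\leq\sqrt L$. Place $N=\lfloor L/\ell\rfloor^\nu$ disjoint cubes of side $\ell$ in the torus. The \emph{core} of a cube is the concentric cube of side $\ell-2r$. Let $\cC$ be the complement of the union of the cores. The proportion of sites in $\cC$ is at most
\[
\theta=2\nu r/\ell+\nu\ell/L=O(\log^{-4}n).
\]

Identify each cube with the torus of side $\ell$. Denote the semigroup of that torus by $\phi_t$, and the complement of its core by $\cC'$. Let $\Psi_t$ be the channel which applies $\phi_t$ and then traces out $\cC'$. We regard $\Psi_t^{\otimes N}$ as a channel on the large torus, which discards the sites outside the cubes and outputs maximally mixed qubits on $\cC$.

The large torus and the union of the $N$ small tori have the same generator once we delete the terms not contained in a single cube. Apply Lemma \ref{cone} to both systems, with $A$ the union of the cores, and take adjoints. For $t\leq\log^{3/2}n$ and $n$ large, we get
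\begin{equation}\label{lc}
\norm{E_\cC\Phi_t-\Psi_t^{\otimes N}}_{1\to1}\leq\zeta,\qquad\norm{E_\cC\Phi_t-\Psi_t^{\otimes N}}_{2\to2}\leq\zeta,\qquad\zeta=e^{-c\log^2n}.
\end{equation}
The second bound follows from the first by interpolation, after decreasing $c$, because both maps are $L^\infty$ contractions. We also take $c\leq\alpha$.

Next let $Y=\Phi_tX$ with $\norm X_2\leq1$ and $t\geq1$. By Lemma \ref{smooth}, $\norm{\Pi_rY}_2\leq\zeta$. A uniform translate of a string of weight at most $r$ avoids $\cC$ with probability at least $1-\theta r$. So some translate $Y'$ of $Y$ satisfies
\begin{equation}\label{shift}
\norm{E_\cC Y'}_2\geq(1-\theta r)\norm Y_2-\zeta,\qquad\text{where }\theta r=O(\log^{-2}n).
\end{equation}
The same holds on the small torus, with $\phi_t$ and $\cC'$.

\subsection{The cores at a critical time}

From now on $\ell=\lceil\log^7n\rceil$, unless stated otherwise. Thus $\theta=O(\log^{-5}n)$ and $N=n^{1-o(1)}$. We write $b=\ell^\nu$, so that $t_0=O(\log\log n)$ in \eqref{burn}. Define
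\[
\eps(t)=\sup_f\norm{\phi_tf-1}_2,\qquad S(t)=\sqrt N\,\eps(t).
\]
The function $S$ is continuous and non-increasing. It is at least $\sqrt N$ at time $0$, and tends to $0$ as $t\to\infty$. We call a sequence of times $t=t(n)$ \emph{critical with parameter} $s$ if $S(t)\to s\in(0,\infty)$. Subsequences of $n$ are allowed.

At a critical time $\eps(t)=n^{-1/2+o(1)}$. We have $\eps(t)\leq e^{-\gamma(t-t_0)}$ for $t\geq t_0$, by \eqref{burn}. We also have $\eps(t)\geq\exp(-(t+2)^C)$, by Lemma \ref{slow} applied to a density $1+X$ with $X$ of weight one. Hence, for large $n$,
\begin{equation}\label{range}
(\log n)^c\leq t\leq C\log n.
\end{equation}
In particular $t_0=o(t)$.

Apply Lemma \ref{slow} to $X=\phi_{t_0}f-1$ and take the supremum over $f$. For $0\leq u\leq\max(1,1/\gamma)$ this gives
\begin{equation}\label{back}
\eps(t-u)\leq\eps(t)^{1-C\sqrt{u/t}}.
\end{equation}
Put $\eta=\log^{-3}n$. As $\sqrt\eta\log n\to0$, every sequence of times in $[t-\eta,t]$ is critical with the same parameter as $t$.

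\begin{lemma}\label{cores}
If $t$ is critical with parameter $s$, then uniformly in $u\in[t-\eta,t]$,
\[
\sup_f\tfrac12\norm{E_\cC\Phi_uf-1}_1\to\erf(s/\sqrt8),\qquad\sup_f\Ent(E_\cC\Phi_uf)\to s^2/2.
\]
\end{lemma}

\paragraph{Proof}
By the previous remark it suffices to treat $u=t$. By \eqref{lc} and Fannes' continuity bound for the entropy, we may replace $E_\cC\Phi_t$ by $\Psi_t^{\otimes N}$, since $n\zeta\to0$. It remains to check the assumptions of Proposition \ref{weak} for $\Psi_t$.

Clearly $\eps_2\leq\eps(t)$. Applying \eqref{shift} on the small torus to $X=\phi_{t_0}f-1$, with $f$ attaining $\eps(t)$, gives $\eps_2\geq(1-o(1))\eps(t)$. So $\sqrt N\eps_2\to s$. By \eqref{hyper} and \eqref{back},
\[
\eps_4\leq\eps(t-1/\gamma)\leq n^{-1/2+o(1)}.
\]

To bound $\mu$, view $T=\Psi_{t-t_0}$ as a real linear map between the spaces of traceless Hermitian operators. Let $(B_j)$ be an orthonormal eigenbasis of $TT^*$, with eigenvalues $s_1^2\geq s_2^2\geq\cdots$. Then \eqref{form} holds with $A_j=\Psi_t^*B_j$, omitting the zero terms, and $m\leq4^b$. For any density $f$,
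\[
|\tau(A_jf)|=|\langle T^*B_j,\phi_{t_0}f-1\rangle|\leq\min(s_j,\eps(t)).
\]
Thus $a_j\leq\min(s_j,\eps(t))$.

Let $k=\lfloor t-t_0\rfloor$ and $w_0=\lceil2\log n/(\alpha k)\rceil$. The map $T$ is $\phi_k$ followed by a contraction, so Lemma \ref{fewmodes} gives
\[
\mu\leq k(4b)^{w_0}\eps(t)+\sum_{w\geq w_0}k(4b)^{w+1}e^{-\alpha wk}.
\]
By \eqref{range}, $\log b=o(k)$ and $k=n^{o(1)}$. Hence the first term is $n^{-1/2+o(1)}$, and the sum is at most $n^{-1+o(1)}$. \qed

\subsection{Neglecting the corridors}

For a positive definite density $f$ and a set $A$, the difference $\Ent f-\Ent E_Af$ is the relative entropy $D(f\Vert E_Af)$. Let
\[
I(f)=\sum_xD(f\Vert E_xf).
\]
Erase the sites of $A$ one at a time. By the data processing inequality, $D(E_Bf\Vert E_BE_xf)\leq D(f\Vert E_xf)$ for any $B$, so
\[
D(f\Vert E_Af)\leq\sum_{x\in A}D(f\Vert E_xf).
\]
Averaging over translations, we find a translate $A$ of $\cC$ such that
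\begin{equation}\label{corridor}
\tfrac12\norm{f-E_Af}_1^2\leq\Ent f-\Ent E_Af\leq\theta I(f),
\end{equation}
where the first bound is the quantum Pinsker inequality.

Along the dynamics, $V$ does not increase the entropy. Convexity of $\Ent$ gives $\tau((E_xf-f)\log f)\leq\Ent E_xf-\Ent f$. Therefore
\begin{equation}\label{production}
\frac d{du}\Ent(\Phi_uf)\leq-\gamma I(\Phi_uf).
\end{equation}

\begin{prop}\label{critical}
If $t$ is critical with parameter $s$, then $\dn(t)\to\erf(s/\sqrt8)$ and $\hn(t)\to s^2/2$.
\end{prop}

\paragraph{Proof}
The lower bounds follow from Lemma \ref{cores}, as $E_\cC$ decreases both distances. For the upper bounds we may assume by continuity that $f$ is positive definite. Put $f_u=\Phi_uf$ and $e(u)=\Ent f_u$. All error terms below are uniform in $f$.

By translation invariance, Lemma \ref{cores} holds for every translate of $\cC$. So \eqref{corridor} and \eqref{production} give a number $B=s^2/2+o(1)$ such that
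\[
e(u)\leq B+\theta I(f_u)\leq B-\frac\theta\gamma e'(u)\qquad\text{for }u\in[t-\eta,t].
\]
Since $e\leq n$ and $\eta/\theta\geq c\log^2n$, Grönwall's lemma yields
\[
e(t)\leq e(t-\eta/2)\leq B+ne^{-\gamma\eta/(2\theta)}=s^2/2+o(1).
\]
This is the upper bound on $\hn(t)$.

Integrating \eqref{production} over $[t-\eta/2,t]$, we now find a time $u$ in this interval with $I(f_u)=O(1/\eta)$. By \eqref{corridor}, some translate $A$ of $\cC$ satisfies $\norm{f_u-E_Af_u}_1^2=O(\theta/\eta)=o(1)$. Using Lemma \ref{cores} once more,
\[
\tfrac12\norm{f_t-1}_1\leq\tfrac12\norm{f_u-1}_1\leq\tfrac12\norm{E_Af_u-1}_1+o(1)\leq\erf(s/\sqrt8)+o(1).\tag*{\qed}
\]

\paragraph{Proof of Theorem \ref{main}}
Let $t=t(n)$ be any sequence of times. Passing to a subsequence, assume that $S(t)\to s\in[0,\infty]$. If $0<s<\infty$, Proposition \ref{critical} gives $\dn(t)-\erf(\sqrt{\hn(t)}/2)\to0$. Critical sequences exist for every parameter in $(0,\infty)$, and $\dn$, $\hn$ and $S$ are non-increasing. Comparing with these sequences shows that $\dn(t)$ and $\hn(t)$ tend to $0$ if $s=0$, and to $1$ and $\infty$ respectively if $s=\infty$. \qed

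\medskip
The same comparison shows that $t_n$ is critical with parameter $\sqrt2$. By \eqref{range}, $t_n\geq(\log n)^c$. Corollary \ref{cutoff} follows from Theorem \ref{main} and the bound $\hn(t+x)\leq e^{-2\gamma x}\hn(t)$.

\subsection{Locating the cutoff}

We first compare the small torus with infinite volume.

\begin{lemma}\label{volume}
Uniformly in $1\leq t\leq\log^{3/2}n$, we have $a(t)=(1+o(1))a_\ell(t)+O(\zeta)$.
\end{lemma}

\paragraph{Proof}
For the moment let $\ell$ be any integer allowed in Subsection \ref{reduction}. Let $a'$ be the $2\to2$ norm of $\Psi_t$ on traceless operators. Since $\Psi_t$ fixes $1$ and $a'\leq1$, the norm of $\Psi_t^{\otimes N}$ on traceless operators is also $a'$. By \eqref{lc}, the corresponding norm of $E_\cC\Phi_t$ is $a'+O(\zeta)$. Applying \eqref{shift} on both tori, we obtain
\begin{equation}\label{compare}
a_L(t)=\bigl(1+O(\log^{-2}n)\bigr)a_\ell(t)+O(\zeta).
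\end{equation}

Now take $\ell=\lceil\log^7n\rceil$ again, and let $L'\geq L$. Replace $L'$ by $\lfloor\sqrt{L'}\rfloor$ repeatedly until it lies in $[L,L^2)$, and then replace it by $\ell$. For large $n$, the estimate \eqref{compare} applies to each step, with $n$ replaced by the volume of the larger torus. The logarithms of these volumes are at least $\log n$ and at least double from one to the next, so the errors are summable. Hence \eqref{compare} holds with $a_{L'}$ in place of $a_L$, uniformly in $L'\geq L$. Let $L'\to\infty$. \qed

\paragraph{Proof of Theorem \ref{location}}
A traceless Hermitian $X$ with $\norm X_2=1$ is a difference of two densities multiplied by $\norm X_1/2\leq1/2$. As $\phi_t$ preserves Hermitian operators, this and \eqref{burn} give
\begin{equation}\label{sandwich}
a_\ell(t)\leq\eps(t)\leq a_\ell(t-t_0).
\end{equation}
Since $\eps(t_n)=n^{-1/2+o(1)}$, Lemma \ref{volume} yields
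\[
a(t_n)\leq n^{-1/2+o(1)},\qquad a(t_n-t_0)\geq n^{-1/2+o(1)}.
\]
We know that $t_n\to\infty$ and $t_0=o(t_n)$. By the definition of $\lambda$, it follows that $\log n/(2t_n)\to\lambda$, whether $\lambda$ is finite or not.

Assume finally that $\cL$ is normal. Then $\norm{\phi_tX}_2^2$ is a positive combination of exponentials in $t$, so $\log\eps(t)$ is a supremum of convex functions and is convex. For $X$ a Pauli string of weight one, Jensen's inequality gives, on every torus,
\[
\norm{\Phi_tX}_2\geq e^{t\Real\langle X,\cL X\rangle}\geq e^{-Ct}.
\]
Thus $\lambda<\infty$. By \eqref{sandwich} and Lemma \ref{volume},
\[
\log\eps(yt_n)=-\lambda yt_n+o(t_n)\qquad\text{for }y\in\{\tfrac12,1,2\}.
\]
The slopes of $\log\eps$ over $[t_n/2,t_n]$ and $[t_n,2t_n]$ therefore both tend to $-\lambda$. By convexity, so does its slope between $t_n$ and $t_n+x$, for any fixed $x\neq0$. Hence $S(t_n+x)\to\sqrt2\,e^{-\lambda x}$ for every $x$, and Proposition \ref{critical} gives $\dn(t_n+x)\to\erf(e^{-\lambda x}/2)$. \qed

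\end{document}
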